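\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\var}{var}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\av}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Fluctuations of a random semidefinite program]{Gaussian fluctuations for the Max-Cut semidefinite program and the infinite-component spin glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

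\begin{abstract}
Let $W_n$ be a normalized Wigner matrix, and let $F_\tau(W_n)$ be the maximum of $\tr(W_nX)+\tau\log\det X$ over all $n\times n$ correlation matrices $X$. For $\tau=0$ this is the value of the Max-Cut semidefinite program. For $\tau>0$ it is the free energy of the mean-field spin glass with infinitely many spin components.

For the Gaussian orthogonal ensemble and every $0\le\tau<1$, we show that $F_\tau(W_n)$ has Gaussian fluctuations of order $n^{1/5}$, and we compute the asymptotic variance. This confirms the exponent predicted by Aspelmeier and Braun.

For $0<\tau<1$, a two moment theorem extends the limit law to all Wigner matrices with bounded fourth moments.
\end{abstract}

\maketitle

\section{Introduction}

The object of this paper is a convex optimization problem whose cost is a random symmetric matrix.

\subsection{Random semidefinite programs}

\begin{definition}[Wigner matrix]\label{def:wigner}
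Fix $C_0\ge 12$. A real symmetric matrix $W_n=n^{-1/2}(\xi_{ij})_{i,j=1}^n$ is called a \emph{Wigner matrix} if
\begin{itemize}
\item the variables $\xi_{ij}$, $i\le j$, are independent and centered,
\item $\E\xi_{ij}^2=1$ for $i<j$, and $\E\xi_{ij}^4\le C_0$ for all $i,j$.
\end{itemize}
If each $\xi_{ij}$ is Gaussian with variance $1+\delta_{ij}$, we say that $W_n$ is drawn from the Gaussian orthogonal ensemble (GOE).
\end{definition}

Let $\mathcal E_n$ be the set of real positive semidefinite $n\times n$ matrices with unit diagonal. For $\tau\ge0$, put
\begin{equation}\label{eq:F}
F_\tau(W):=\max_{X\in\mathcal E_n}\big\{\tr(WX)+\tau\log\det X\big\},
\end{equation}
where the second term is absent if $\tau=0$. The program $F_0$ is the relaxation of $\max_{x\in\{\pm1\}^n}x^\T Wx$ used by Goemans and Williamson \cite{GW} for Max-Cut. It obeys the following law of large numbers.

\begin{theorem}[Montanari--Sen, \cite{MS}]
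If $W_n$ is drawn from the GOE, then $F_0(W_n)/n\to2$ in probability.
\end{theorem}

To first order, then, the $n$ constraints $X_{ii}=1$ have the same effect as the single constraint $\tr X=n$. Under the latter the maximum is $n$ times the largest eigenvalue, which has Tracy--Widom fluctuations of order $n^{1/3}$ \cite{TW}. It is natural to ask what replaces this limit theorem for $F_0$.

\subsection{Spin glasses with infinitely many components}

Let $v_1,\dots,v_n$ be independent uniform unit vectors in $\R^m$. For $m\ge n$ their Gram matrix has density proportional to $(\det X)^{(m-n-1)/2}$ on $\mathcal E_n$. Laplace's method gives, for $\tau>0$,
$$F_\tau(W)=\lim_{m\to\infty}\frac{2\tau}{m}\log\E_v\exp\Big(\frac m{2\tau}\sum_{i,j}W_{ij}\,v_i\cdot v_j\Big).$$
Thus $F_\tau$ is, up to normalization, the free energy at temperature $\tau$ of the Sherrington--Kirkpatrick model with infinitely many spin components. The spin glass phase is $\tau<1$.

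In \cite{H}, Hastings studied the ground state and the spin glass phase of this model. His arguments and those of Aspelmeier and Moore \cite{AM} indicate that the spins condense into a subspace of dimension about $n^{2/5}$, at an energy cost of order $n^{3/5}$; see \cite{LDY} for simulations. For $\tau=0$, the rank of the optimizer and related questions about the value are treated in the recent preprints \cite{BN,ORS}.

In \cite{AB}, Aspelmeier and Braun considered the sample-to-sample fluctuations of the free energy. From a non-rigorous computation of bond chaos, they concluded that the fluctuation exponent lies between $1/5$ and $3/10$, and they predicted that it equals $1/5$. For comparison, Baik and Lee \cite{BaL} proved that the spherical model has exponent $1/3$ and a Tracy--Widom limit at low temperature.

As far as we know, neither the order nor the law of the fluctuations of $F_\tau$ has been established for any $\tau<1$. The Gaussian Poincar\'e inequality bounds the variance by $\frac2n\E\tr X^2$, where $X$ is the optimizer. We will see that $\E\tr X^2=n^{8/5+o(1)}$, so this bound cannot give an exponent below $3/10$. Asymptotics for the correction of order $n^{3/5}$ are also far too coarse to detect the fluctuations.

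Our conventions for asymptotic notation are collected in Section \ref{sec:notation}.

\section{Main Results}

For $0\le\tau<1$, define
$$c_\tau:=\frac{2-\tau}{3\pi}\left(\frac{15\pi(1-\tau)}{2(2-\tau)}\right)^{4/5}.$$
In particular $c_0=\frac2{3\pi}(\frac{15\pi}4)^{4/5}\approx1.53$. Our first result proves the prediction of \cite{AB} throughout the spin glass phase, zero temperature included, and identifies the limit law.

\begin{theorem}[Gaussian fluctuations]\label{thm:clt}
Fix $0\le\tau<1$, and let $W_n$ be drawn from the GOE. Then $\Var F_\tau(W_n)=(c_\tau^2+o(1))n^{2/5}$, and
\begin{equation}\label{eq:clt}
\frac{F_\tau(W_n)-\E F_\tau(W_n)}{c_\tau n^{1/5}}\longrightarrow N(0,1)
\end{equation}
in distribution as $n\to\infty$.
\end{theorem}

At positive temperature, the law of $F_\tau$ is determined by two moments of the entries on all scales much larger than one.

\begin{theorem}[Two Moment theorem]\label{thm:two}
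Fix $\tau>0$. There is a constant $C$, depending only on $\tau$ and $C_0$, such that for any two Wigner matrices $W_n,W_n'$ and any smooth $\varphi:\R\to\R$ whose derivatives of orders $1,\dots,6$ are bounded,
$$\big|\E\varphi(F_\tau(W_n)-\tr W_n)-\E\varphi(F_\tau(W_n')-\tr W_n')\big|\le C\max_{1\le k\le6}\|\varphi^{(k)}\|_\infty .$$
\end{theorem}

Note that $\tr W_n$ is centered and has bounded variance. We apply Theorem \ref{thm:two} first to $\varphi(x)=x$, and then to test functions varying on the scale $n^{1/5}$, to obtain the following.

\begin{corollary}[Universality of the fluctuations]\label{cor:univ}
If $0<\tau<1$, then \eqref{eq:clt} holds for every sequence of Wigner matrices.
\end{corollary}

\begin{remark}
We expect Corollary \ref{cor:univ} to hold for $\tau=0$ as well, but we do not prove this. Our constant in Theorem \ref{thm:two} diverges as $\tau\to0$.
\end{remark}

Theorem \ref{thm:clt} also shows that a perturbation of relative variance much larger than $n^{-1/5}$ decorrelates the optimizer.

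\begin{corollary}[Disorder chaos]\label{cor:chaos}
Fix $0\le\tau<1$. Let $W_n,W_n'$ be independent GOE matrices, and let $X_t$ be the optimizer in \eqref{eq:F} for $e^{-t}W_n+\sqrt{1-e^{-2t}}\,W_n'$. Then, uniformly for $0<t\le1$,
$$0\le\frac{\E\tr(X_0X_t)}{\E\tr X_0^2}=O\Big(\frac1{tn^{1/5}}\Big).$$
\end{corollary}

\subsection{Reduction to a linear statistic}

Set
\begin{equation}\label{eq:kappa}
b:=1-\frac\tau2,\qquad \kappa:=\Big(\frac{15\pi(1-\tau)}{4bn}\Big)^{2/5},\qquad f(x):=\frac b2(x-2+\kappa)_+^2 .
\end{equation}
We deduce Theorem \ref{thm:clt} from the next result, which attributes the fluctuations to the eigenvalues within $\kappa$ of the upper edge.

\begin{theorem}[Reduction to the edge]\label{thm:red}
Fix $0\le\tau<1$, and let $W_n$ be drawn from the GOE. Then
$$\Var\big(F_\tau(W_n)-n\tr f(W_n)\big)=O(n^{2/5-1/400}).$$
\end{theorem}

We never compute $F_\tau$ to precision $n^{1/5}$. Instead we find its gradient to leading order and use two variance inequalities, one for the eigenvectors and one for the eigenvalues. The first improves on the Gaussian Poincar\'e inequality because the optimizer almost commutes with $W_n$. The second improves on it because the eigenvalues repel.

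\subsection{Overview}

Section \ref{sec:tools} contains notation and the results we quote. In Section \ref{sec:cert}, we construct a nearly optimal primal--dual pair. The construction makes precise the picture of \cite{H,AM}, and a resolvent correction is also used in \cite{ORS}. We claim no priority for this step when $\tau=0$, but we prove it in full, since we need a polynomial error that is uniform under perturbations of the spectrum. Section \ref{sec:frob} bounds the Frobenius norm of the optimizer. Theorems \ref{thm:red} and \ref{thm:clt} and Corollary \ref{cor:chaos} are proved in Section \ref{sec:var}. Theorem \ref{thm:two} is proved in Section \ref{sec:two} by Lindeberg replacement, a method applied to random matrices in \cite{C1,TV} and to the first-order behavior of $F_0$ in \cite{MS}.

\section{General tools and notation}\label{sec:tools}

Until Section \ref{sec:two}, the number $\tau\in[0,1)$ is fixed and $n$ is large.

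\subsection{Notation}\label{sec:notation}

Both $X\ll Y$ and $X=O(Y)$ mean $|X|\le CY$, where $C$ may depend on fixed parameters such as $\tau$. We write $X\asymp Y$ if $X\ll Y\ll X$.

\begin{definition}[Overwhelming probability]
An event holds \emph{with overwhelming probability} if its complement has probability $O_A(n^{-A})$ for each $A>0$. We write $X\prec Y$, or $X=O_\prec(Y)$, if for each $\eps>0$ the bound $|X|\le n^\eps Y$ holds with overwhelming probability.
\end{definition}

Such bounds will be uniform in all indices, and we take union bounds over polynomially many of them without comment.

The operator, Frobenius and trace norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$. We put $\av A:=\frac1n\tr A$, identify scalars with multiples of the identity, and order symmetric matrices as quadratic forms. Besides \eqref{eq:kappa}, we use the small parameters
$$\theta:=\kappa^{1/5},\qquad\omega:=\kappa^{1/24}.$$
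When checking exponents it helps to remember that $n\asymp\kappa^{-5/2}$.

\subsection{Tools}

A GOE matrix can be written as $W=O\diag(\lambda)O^\T$, where $\lambda_1>\dots>\lambda_n$ and $O=(u_1,\dots,u_n)$ is an independent Haar orthogonal matrix. The signs of the $u_a$ play no role, so the following standard facts apply.

\begin{lemma}[Haar measure; {\cite[Section 4.4]{AGZ}}]\label{lem:haar}
Let $O$ be Haar distributed on $SO(n)$, and let $\phi$ be $L$-Lipschitz for the Frobenius norm. Then $\Var\phi\ll n^{-1}\E\|\nabla\phi\|_F^2$ and $\P(\phi\ge\E\phi+t)\le\exp(-cnt^2/L^2)$, where $c>0$ is absolute.
\end{lemma}

\begin{lemma}[Random rotations]\label{lem:rot}
Let $\Pi$ be the orthogonal projection onto a subspace of $\R^n$ of dimension $d\ge n/2$. Let $B=\Pi B\Pi$ be a fixed symmetric operator on this subspace, conjugated by a Haar orthogonal transformation of the subspace. For fixed $n\times k$ matrices $A,A'$,
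$$\Big\|A^\T\Big(B-\frac{\tr B}d\Pi\Big)A'\Big\|\prec\|A\|\|A'\|\,\frac{\sqrt k\,\|B\|_F+k\|B\|}n .$$
\end{lemma}

\begin{proof}
Represent a uniform unit vector as a normalized Gaussian vector. The Hanson--Wright inequality shows that, for a fixed unit vector $v$ in the subspace,
$$|v^\T Bv-d^{-1}\tr B|\ll(\sqrt t\,\|B\|_F+t\|B\|)/n$$
with probability $1-O(e^{-t})$; for $t\gg n$ the bound is trivial. Take $t=n^\eps k$, and use a $1/4$-net of the unit sphere in the span of the columns of $\Pi A$ and $\Pi A'$. Such a net needs at most $9^{2k}$ points.
\end{proof}

The density of $\lambda$ is proportional to $e^{-\frac n4\sum\lambda_a^2}\prod_{a<a'}(\lambda_a-\lambda_{a'})$ on a convex set. The Hessian $\mathcal H$ of its negative logarithm is given by
$$v^\T\mathcal Hv=\frac n2\sum_av_a^2+\sum_{a<a'}\frac{(v_a-v_{a'})^2}{(\lambda_a-\lambda_{a'})^2}.$$
Write $\|w\|_*^2:=w^\T\mathcal H^{-1}w$, and note that $\|w\|_*^2\le\frac2n\|w\|^2$.

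\begin{lemma}[Brascamp--Lieb inequality; \cite{BL}]\label{lem:BL}
If $\phi$ is locally Lipschitz and $\phi(\lambda)$ is square integrable, then $\Var\phi(\lambda)\le\E\|\nabla\phi(\lambda)\|_*^2$.
\end{lemma}

\begin{lemma}[Central limit theorem at the edge; \cite{LSX,LX}]\label{lem:edge}
Let $g\in C_c^2(\R)$, and let $n^{-2/3+c}\le\eta\le n^{-c}$ for a fixed $c>0$. After a deterministic centering, $\sum_ag((\lambda_a-2)/\eta)$ converges in distribution to a Gaussian variable with variance
$$V(g):=\frac1{4\pi^2}\iint_{\R^2}\Big(\frac{g(-x^2)-g(-y^2)}{x-y}\Big)^2dx\,dy .$$
\end{lemma}

\subsection{Admissible spectra}

Define $\gamma_a$ by $\frac1{2\pi}\int_{\gamma_a}^2\sqrt{4-x^2}\,dx=a/n$, and set
$$s_a:=2-\gamma_a\asymp(a/n)^{2/3},\qquad r:=\#\{a:s_a\le3\kappa\}\asymp\kappa^{-1}.$$

\begin{definition}
A vector $\lambda\in\R^n$ is \emph{admissible} if $\|\lambda-\gamma\|_\infty\le\kappa/10$. It is \emph{typical} if it is strictly decreasing and $\|\lambda-\gamma\|_\infty\le\omega\kappa$.
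\end{definition}

By rigidity \cite{EYY}, the GOE spectrum satisfies $\|\lambda-\gamma\|_\infty\prec n^{-2/3}$. Hence it is typical with overwhelming probability.

Let $\mu=\mu(\lambda)$ be the solution of $b\sum_a(\lambda_a-\mu)_+=1-\tau$. The semicircle density at $2-s$ is $\pi^{-1}\sqrt s\,(1+O(s))$, so our choice of $\kappa$ gives $b\sum_a(\kappa-s_a)_+=1-\tau+O(\kappa)$. It follows that $\mu(\gamma)=2-\kappa+O(\kappa^2)$. By monotonicity,
\begin{equation}\label{eq:mu}
|\mu(\lambda)-2+\kappa|\le\|\lambda-\gamma\|_\infty+O(\kappa^2).
\end{equation}

Suppose that $G=\sum_ag_au_au_a^\T$, where $0<g_a\ll1/\kappa$ and $1/g_a=s_a+O(\kappa)$. Then $g_a\asymp(\kappa+s_a)^{-1}$. The integral of $(2-x)^{-1}$ against the semicircle law equals $1$, and comparing sums with integrals gives
\begin{equation}\label{eq:sums}
\begin{gathered}
\av G=1+O(\kappa^{1/2}),\qquad\av{G^2}\ll\kappa^{-1/2},\\
\frac1n\sum_{a\le k}g_a\ll(k/n)^{1/3},\qquad\frac1n\sum_{a>k}g_a^2\ll(k/n)^{-1/3}.
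\end{gathered}
\end{equation}
If the $g_a$ are independent of $O$, Lemma \ref{lem:rot} also gives
\begin{equation}\label{eq:Gii}
G_{ii}=\av G+O_\prec(\kappa).
\end{equation}

\subsection{The duality gap}

We work with $\rho=X/n$ and call $\rho$ \emph{feasible} if $n\rho\in\mathcal E_n$. Thus $F_\tau(W)/n$ is the maximum of
$$\Psi_W(\rho):=\tr(W\rho)+\tau\av{\log(n\rho)}$$
over feasible $\rho$. Let $\rho_W$ be the maximizer of least Frobenius norm. The function $F_\tau/n$ is convex and $1$-Lipschitz, and
\begin{equation}\label{eq:subgrad}
F_\tau(W')/n\ge F_\tau(W)/n+\tr((W'-W)\rho_W).
\end{equation}
Every maximizer is a subgradient in this sense, so the maximizer is unique for almost every $W$.

Let $\psi(x):=x-\tau-\tau\log(x/\tau)$, with $\psi(x):=x$ if $\tau=0$. By calculus,
\begin{equation}\label{eq:psi}
\psi(x)\ge\frac{(x-\tau)^2}{2(x+\tau)}\qquad(x\ge0),
\end{equation}
where $0/0:=0$. For $S>0$ and $\rho\ge0$, feasible or not, define
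\begin{align*}
\Delta(S,\rho)&:=\av{\psi(nS^{1/2}\rho S^{1/2})}\\
&\phantom{:}=\tr(S\rho)-\tau\av{\log(n\rho)}-\tau\av{\log S}-\tau+\tau\log\tau .
\end{align*}
This quantity is nonnegative. If $S+W$ is diagonal, then $\Delta(S,\rho)+\Psi_W(\rho)$ takes the same value at all feasible $\rho$. For such $S$ and $\rho$ we therefore have
\begin{equation}\label{eq:gap}
\Delta(S,\rho_W)\le\Delta(S,\rho),\qquad\Psi_W(\rho)\ge F_\tau(W)/n-\Delta(S,\rho).
\end{equation}

\section{An approximate optimizer}\label{sec:cert}

In this section $\lambda$ is a deterministic admissible vector, $O$ is Haar distributed, and $W=O\diag(\lambda)O^\T$. All bounds are uniform in $\lambda$. With $\mu=\mu(\lambda)$, put
$$Q:=(W-\mu)_+,\qquad K:=(\mu-W)_+,\qquad G:=(K+\kappa)^{-1}.$$
Then $\tr Q=(1-\tau)/b$. By \eqref{eq:mu}, we have $\|Q\|\ll\kappa$, the range of $Q$ lies in the span of $u_1,\dots,u_r$, and $G$ satisfies \eqref{eq:sums} and \eqref{eq:Gii}.

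\begin{proposition}[A primal--dual pair]\label{prop:cert}
On an enlarged probability space, there are a number $\mu'=2+O(\kappa)$ and a diagonal matrix $D$, with $\|D\|\prec\kappa^{1/2}$ and $\av D\prec(\kappa/n)^{1/2}$, such that the following hold for $S:=\mu'+D-W$ with overwhelming probability.
\begin{enumerate}[(a)]
\item $\omega\kappa\le S\le5$.
\item There is a feasible $\hat\rho$ with $\Delta(S,\hat\rho)\ll\omega\kappa$ and $\|\hat\rho-bQ-\frac\tau nG\|_1\le\omega$.
\end{enumerate}
\end{proposition}

\subsection{The diagonal matrix}

Let $Z$ be an $n\times r$ standard Gaussian matrix with rows $z_i^\T$. We realize $U:=(u_1,\dots,u_r)$ as $Z(Z^\T Z)^{-1/2}$. Given $Z$, the remaining columns of $O$ form a uniformly random orthonormal basis of the complement. Put $y:=U^\T QU$, a deterministic diagonal matrix, and define
$$D_{ii}:=\tfrac12(z_i^\T yz_i-\tr y),\qquad q:=\E D_{ii}^2=\tfrac12\tr y^2\ll\kappa,\qquad Y:=D-Q.$$
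We take $\mu':=\mu+q+2\omega\kappa$, so that
\begin{equation}\label{eq:S}
S=K+Y+q+2\omega\kappa .
\end{equation}
The $D_{ii}$ are independent and centered, and all moments of $\kappa^{-1/2}D_{ii}$ are bounded. This gives the stated bounds on $D$. Let $P_k$ be the projection onto the span of $u_1,\dots,u_k$, and let $\Pi:=1-P_r$.

\begin{lemma}\label{lem:block}
We have $\|U^\T e_i\|\prec\kappa^{3/4}$ and $nQ_{ii}=\tr Q+2D_{ii}+O_\prec(\kappa^{3/4})$. If $\tilde Y$ is either $Y$ or $\kappa^{-1/2}(D^2-q)$, then $\tr(\Pi\tilde Y)\prec(\kappa n)^{1/2}$ and
$$\|P_k\tilde YP_k\|\prec(\kappa k/n)^{1/2}\qquad(r\le k\le n).$$
\end{lemma}

\begin{proof}
Gaussian integration gives $\E D_{ii}z_iz_i^\T=y$ and $\E D_{ii}^2z_iz_i^\T=q+2y^2$. For $j=0,1,2$, the matrix $D_{ii}^jz_iz_i^\T$ has norm $O_\prec(\kappa^{j/2}r)$, and the expectation of its square has norm $O(\kappa^jr)$. After truncation, the matrix Bernstein inequality \cite{T} yields
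$$\|n^{-1}Z^\T D^jZ-\E D_{11}^jz_1z_1^\T\|\prec\kappa^{j/2}(r/n)^{1/2}\asymp\kappa^{j/2+3/4}.$$
The case $j=0$ shows that $U=n^{-1/2}ZM$, where $M$ is symmetric and $\|M-1\|\prec\kappa^{3/4}$. The first two claims follow, since $\|z_i\|^2\prec r$ and $nQ_{ii}=z_i^\T MyMz_i$. The cases $j=1,2$ give $\|U^\T\tilde YU\|\prec\kappa^{5/4}$, which is the last claim for $k=r$.

We also have $\|\tilde Y\|\prec\kappa^{1/2}$ and $\tr\tilde Y\prec(\kappa n)^{1/2}$, and hence $\tr(\Pi\tilde Y)\prec(\kappa n)^{1/2}$. Now condition on $Z$, and let $P':=P_k-P_r$. Lemma \ref{lem:rot} with $B=P'$ and $A=A'=\tilde YU$ gives $\|P'\tilde YU\|^2\prec\kappa k/n$. Rotating $\Pi\tilde Y\Pi$ instead of $P'$, the same lemma gives $\|P'\tilde YP'\|\prec(\kappa k/n)^{1/2}$.
\end{proof}

\subsection{Second order perturbation}

Let $k_j:=\min(2^jr,n)$ and $t_j:=(k_j/n)^{2/3}$. Choose $N$ among the $k_j$ with $N\asymp n\theta^{3/2}$, and set
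$$P:=P_N,\qquad R:=G(1-P).$$
By \eqref{eq:sums},
\begin{equation}\label{eq:R}
\av R=1+O(\theta^{1/2}),\qquad\av{R^2}\ll\theta^{-1/2},\qquad\|R\|\ll\theta^{-1}.
\end{equation}

\begin{lemma}\label{lem:second}
One has
\begin{gather}
\|G^{1/2}PYPG^{1/2}\|\prec\theta^{1/4},\qquad\|G^{1/2}PYG^{1/2}\|_F^2\prec n\kappa\theta^{1/2},\label{eq:low}\\
\|PYRYP-qP\|\prec\kappa\theta^{1/2}.\label{eq:YRY}
\end{gather}
\end{lemma}

\begin{proof}
Let $\pi_0:=P_r$ and $\pi_j:=P_{k_j}-P_{k_{j-1}}$. On the range of $\pi_j$ we have $G\asymp1/t_j$. For $i\le j$, Lemma \ref{lem:block} gives
$$\|G^{1/2}\pi_iY\pi_jG^{1/2}\|\prec(\kappa/t_i)^{1/2}t_j^{1/4}.$$
This block has rank at most $nt_i^{3/2}$, so its squared Frobenius norm is $O_\prec(n\kappa\sqrt{t_it_j})$. There are $O(\log^2n)$ blocks, and \eqref{eq:low} follows.

Next, condition on $Z$ and $u_1,\dots,u_N$, and apply Lemma \ref{lem:rot} with $B=R$ and $k=N$. By \eqref{eq:R},
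$$\|PYRYP-PY(1-P)YP\|\prec\kappa\theta^{1/2}.$$
Moreover $\|Y^2-D^2\|\prec\kappa^{3/2}$, while Lemma \ref{lem:block} gives $\|PYP\|^2\prec\kappa\theta^{3/2}$ and $\|P(D^2-q)P\|\prec\kappa\theta^{3/4}$. This proves \eqref{eq:YRY}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cert}(a)]
The upper bound is clear. On the range of $1-P$, the form $K+Y+q$ is at least $(1-\eta)G^{-1}$, where $0\le\eta\prec\kappa^{1/2}/\theta$. Write a unit vector as $v+v'$, with $Pv=v$ and $Pv'=0$. Completing the square and using \eqref{eq:YRY}, we get
$$2v'^\T Yv+v'^\T(K+Y+q)v'\ge-\frac{v^\T YRYv}{1-\eta}\ge-q\|v\|^2-O_\prec(\kappa\theta^{1/2}).$$
By \eqref{eq:low}, $v^\T Yv\prec\theta^{1/4}v^\T(K+\kappa)v$ uniformly in $v$. Since $K\ge0$, it follows that
$$v^\T(K+Y+q)v\ge q\|v\|^2-O_\prec(\kappa\theta^{1/4}).$$
Add the two bounds. As $\theta^{1/4}=\kappa^{1/20}$, we find that $K+Y+q\ge-\omega\kappa$ with overwhelming probability. The claim follows from \eqref{eq:S}.
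\end{proof}

\subsection{The feasible matrix}

We build $\hat\rho$ from a condensate and a thermal part,
$$\sigma:=(1-RY)Q(1-YR),\qquad\sigma':=G-RYR .$$

\begin{lemma}\label{lem:diag}
For every $i$,
\begin{align*}
n\sigma_{ii}&=\tr Q+2(1-\tr Q)D_{ii}+O_\prec(\sqrt{\kappa\theta}),\\
\sigma'_{ii}&=\av G-D_{ii}+O_\prec(\sqrt{\kappa\theta}).
\end{align*}
\end{lemma}

\begin{proof}
Condition on $Z$, and write $R=g\Pi+R^\circ$, where $g:=\tr R/(n-r)=1+O(\theta^{1/2})$. For a vector $v$ determined by $Z$, Lemma \ref{lem:rot} gives
\begin{equation}\label{eq:iso}
e_i^\T R^\circ v\prec\theta^{-1/4}n^{-1/2}\|v\|.
\end{equation}
We use Lemma \ref{lem:block} throughout. Since $\|YQe_i\|\prec\kappa^{9/4}$, we have $n(R^\circ YQ)_{ii}\prec\kappa\theta^{-1/4}$. Also,
$$n(\Pi YQ)_{ii}=nD_{ii}Q_{ii}-n(Q^2)_{ii}-n(P_rYP_rQ)_{ii}=D_{ii}\tr Q+O_\prec(\kappa).$$
Therefore $n(RYQ)_{ii}=D_{ii}\tr Q+O_\prec(\sqrt{\kappa\theta})$. Next, the vector
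$$U^\T Y\Pi e_i=(D_{ii}-y-U^\T YU)U^\T e_i$$
has norm $O_\prec(\kappa^{5/4})$. Together with \eqref{eq:iso} for $v=Yu_a$, this gives
$$n(RYQYR)_{ii}=n\sum_{a\le r}y_{aa}(e_i^\T RYu_a)^2\prec\kappa\theta^{-1/2}.$$
Expanding $\sigma$ now proves the first formula.

For the second, \eqref{eq:Gii} reduces us to estimating $(RYR)_{ii}$. We have $(\Pi Y\Pi)_{ii}=D_{ii}+O_\prec(\kappa^{5/4})$, and \eqref{eq:iso} gives $(R^\circ Y\Pi)_{ii}\prec\kappa$. It remains to bound $w^\T Yw$ for $w:=R^\circ e_i$, a vector of length $O(1/\theta)$. Its component along $\Pi e_i$ is $O_\prec(\theta^{-1/4}n^{-1/2})$ by \eqref{eq:iso}. By rotation invariance, the rest of $w$ has a uniformly distributed direction in the orthogonal complement of $\Pi e_i$ within the range of $\Pi$. The trace of $Y$ on that space is $O_\prec(\sqrt{\kappa n})$. Lemma \ref{lem:rot} thus yields $w^\T Yw\prec\theta^{-2}(\kappa/n)^{1/2}\ll\kappa$.
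\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cert}(b)]
Set
$$\rho_1:=b'\sigma+\frac\tau n\sigma',\qquad b':=\frac{1-\tau\av G}{\tr Q}=b+O(\kappa^{1/2}).$$
Since $2b(1-\tr Q)=\tau$, the terms in Lemma \ref{lem:diag} involving $D_{ii}$ cancel to leading order, and
\begin{equation}\label{eq:rho1}
n(\rho_1)_{ii}=1+O_\prec(\sqrt{\kappa\theta}).
\end{equation}

We now estimate $\Delta(S,\rho_1)$. The identities $KQ=RQ=0$ and $R(K+\kappa)R=R$ give
$$\tr((K+Y+q)\sigma)=\tr(QY)+\tr(Q(q-YRY))+\tr(QYR(Y+q-\kappa)RY).$$
By Lemma \ref{lem:block} and \eqref{eq:YRY}, the right side is $O_\prec(\kappa^{5/4}+\kappa\theta^{1/2}+\kappa^{3/2}\theta^{-2})=O_\prec(\kappa^{11/10})$. Moreover $\|\sigma-Q\|_1\prec\kappa^{1/2}/\theta$. Hence $\tr(S\sigma)\ll\omega\kappa$ with overwhelming probability.

Suppose $\tau>0$, and let $A:=R^{1/2}YR^{1/2}$, so that $\|A\|\prec\kappa^{3/10}$. Then
$$\sigma'=G^{1/2}(1-A)G^{1/2},\qquad G^{1/2}SG^{1/2}=1+A+B,$$
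where $\av{B^2}\prec\kappa\theta^{1/2}+\kappa^2\av{G^2}\ll\kappa^{11/10}$ by \eqref{eq:S} and \eqref{eq:low}. The eigenvalues of $S^{1/2}\sigma'S^{1/2}$ are those of
$$1-A^2+(1-A)^{1/2}B(1-A)^{1/2},$$
and they exceed $1/n$ by part (a). For $x\ge1/n$ we have $x-1-\log x\ll(x-1)^2\log n$, and so $\Delta(S,\frac\tau n\sigma')\prec\av{A^4}+\av{B^2}\prec\kappa^{11/10}$. If $\tau=0$, this gap vanishes. In both cases, monotonicity of the determinant gives
$$\Delta(S,\rho_1)\le b'\tr(S\sigma)+\Delta(S,\tfrac\tau n\sigma')\ll\omega\kappa$$
with overwhelming probability.

Finally, let $\zeta$ be diagonal with $1+\zeta_{ii}=(n(\rho_1)_{ii})^{-1/2}$, and put $\rho_\pm:=(1\pm\zeta)\rho_1(1\pm\zeta)$. Then $\hat\rho:=\rho_+$ is feasible, and by \eqref{eq:rho1},
$$\Delta(S,\rho_+)+\Delta(S,\rho_-)-2\Delta(S,\rho_1)=2\tr(S\zeta\rho_1\zeta)-2\tau\av{\log(1-\zeta^2)}\prec\kappa\theta .$$
As $\Delta(S,\rho_-)\ge0$, we get $\Delta(S,\hat\rho)\ll\omega\kappa$. The bounds above on $\zeta$, $b'-b$ and $\sigma-Q$, together with $\|RYR\|\prec\kappa^{1/10}$, show that $\|\hat\rho-bQ-\frac\tau nG\|_1\prec\kappa^{1/10}$.
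\end{proof}

\section{The Frobenius norm of the optimizer}\label{sec:frob}

Here we show that the optimizer is spread over many directions.

\begin{proposition}\label{prop:frob}
If $W$ is drawn from the GOE, then $\|\rho_W\|_F^2\prec\kappa$.
\end{proposition}

We need two lemmas. The first refines the Gaussian comparison proof of the bound $\E\lambda_1\le2$ (see \cite{DS}). For $d\in\R^n$, write $\var(d):=\min_c\frac1n\sum_i(d_i-c)^2$. For $\sigma\ge0$, let $d(\sigma)$ be the vector with entries $\sqrt{n\sigma_{ii}}$.

\begin{lemma}\label{lem:SF}
Let $W$ be drawn from the GOE. With overwhelming probability, every $\sigma\ge0$ with $\tr\sigma\le1$ satisfies
$$\frac{\|\sigma\|_F^2}{4\log^2n}\le\tr((2-W)\sigma)+\var(d(\sigma))+O(\kappa).$$
\end{lemma}

\begin{proof}
Write $\sigma=VxV^\T$, with $V$ orthogonal and $x=\diag(x_a)\ge0$. Let $\Gamma$ be an $n\times n$ standard Gaussian matrix. We compare the Gaussian processes
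$$\mathcal X_{V,x}:=\tr(W\sigma),\qquad\mathcal Y_{V,x}:=2n^{-1/2}\tr(\Gamma^\T Vx).$$
Their increments have variances $\frac2n\|\sigma-\sigma'\|_F^2$ and $\frac4n\|Vx-V'x'\|_F^2$. With $M:=V^\T V'$, we have
\begin{align*}
&2\|Vx-V'x'\|_F^2-\|\sigma-\sigma'\|_F^2\\
&\qquad=\|x-x'\|_F^2+2\sum_ax_ax_a'(1-M_{aa})^2+2\sum_{a\ne l}x_ax_l'M_{al}^2\ge0 .
\end{align*}
The Sudakov--Fernique inequality for processes with equal means \cite[Theorem 2.2.3]{AT} gives $\E\sup(\mathcal X+\phi)\le\E\sup(\mathcal Y+\phi)$, where we choose
$$\phi:=\frac{\|x\|_F^2}{4\log^2n}-2\tr x-\var(d),\qquad d=d(\sigma).$$

Put $\chi_i:=(\sum_ax_a\Gamma_{ia}^2)^{1/2}$. By Cauchy--Schwarz in each row, $\mathcal Y\le\frac2n\sum_i\chi_id_i$. Since $\frac1n\|d\|^2=\tr x$ and $\var(\chi)\le\frac2n\|\chi-d\|^2+2\var(d)$, we obtain
\begin{equation}\label{eq:Yphi}
\mathcal Y+\phi\le\Big(\frac1n\|\chi\|^2-\tr x\Big)-\frac12\var(\chi)+\frac{\|x\|_F^2}{4\log^2n}.
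\end{equation}
With overwhelming probability, all $|\Gamma_{ia}|$ are at most $\log n$, the columns of the array $(\Gamma_{ia}^2)$ have empirical means within $\kappa$ of $1$, and their empirical covariance matrix is entrywise within $\kappa$ of twice the identity. On this event, for every $x$, the bracket in \eqref{eq:Yphi} is at most $\kappa$, and
$$4\log^2n\cdot\var(\chi)\ge\var\big((\chi_i^2)_i\big)\ge2\|x\|_F^2-\kappa .$$
Off this event, we bound \eqref{eq:Yphi} by $1+\max\Gamma_{ia}^2$. Hence $\E\sup(\mathcal X+\phi)\le O(\kappa)$. The supremum is a $1$-Lipschitz function of $W$, so by Gaussian concentration it lies within $O_\prec(n^{-1/2})$ of its mean.
\end{proof}

\begin{lemma}\label{lem:had}
Let $\lambda$ be admissible, $O$ Haar distributed, and $G_1:=(2+\kappa-W)^{-1}$. With overwhelming probability, every diagonal matrix $\zeta$ of trace zero satisfies
$$\|G_1^{1/2}\zeta G_1^{1/2}\|_F\ll\sqrt{\log n}\,\|\zeta\|_F .$$
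\end{lemma}

\begin{proof}
Note that \eqref{eq:sums} and \eqref{eq:Gii} apply to $G_1$. For nonempty $I\subset\{1,\dots,n\}$, let $\zeta_I:=\diag(\mathbf 1_I)-|I|/n$ and $\phi_I:=\|G_1^{1/2}\zeta_IG_1^{1/2}\|_F$. Since $\zeta_I$ is traceless, $\E(u_a^\T\zeta_Iu_l)^2\ll|I|/n^2$ for all $a,l$. Thus $\E\phi_I^2\ll|I|\av{G_1}^2\ll|I|$. The function $\phi_I$ is $O(1/\kappa)$-Lipschitz in $O$. By Lemma \ref{lem:haar}, $\phi_I\ll|I|^{1/2}$ outside an event of probability $\exp(-c|I|n^{1/5})$. With overwhelming probability this holds for all $I$ at once.

Now let $\zeta\ge0$ be diagonal, with entries $\zeta_1^*\ge\dots\ge\zeta_n^*$ in decreasing order and level sets $I_t:=\{i:\zeta_{ii}>t\}$. Then $\zeta-\av\zeta=\int_0^\infty\zeta_{I_t}\,dt$, and
$$\int_0^\infty|I_t|^{1/2}dt=\sum_k\zeta_k^*(\sqrt k-\sqrt{k-1})\ll\sqrt{\log n}\,\|\zeta\|_F .$$
Apply this to the positive and negative parts of a traceless $\zeta$.
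\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:frob}]
We may assume that $\lambda$ is typical and that the conclusions of Proposition \ref{prop:cert} and of the two lemmas hold. Write $\rho=\rho_W$ and $S_1:=G_1^{-1}$. Then $S-S_1-D$ is a scalar of size $O(\kappa)$. By concavity of $\log\det$ and \eqref{eq:Gii},
$$\Delta(S_1,\rho)-\Delta(S,\rho)\le\av{S_1-S}+\tau\av{G_1(S-S_1)}=O(\kappa).$$
Together with \eqref{eq:gap}, this gives $\Delta(S_1,\rho)\ll\kappa$.

Let $\Xi:=nS_1^{1/2}\rho S_1^{1/2}$. Split $\Xi-\tau=\Xi_1+\Xi_2$ according to whether the eigenvalue of $\Xi$ is at most $2\tau$ or larger. Then $\Xi_2\ge0$, and \eqref{eq:psi} gives $\av{\Xi_1^2}+\av{\Xi_2}\ll\kappa$. Set $\sigma:=\frac1nG_1^{1/2}\Xi_2G_1^{1/2}$. We have $0\le\rho-\sigma\le\frac{2\tau}nG_1$, and therefore
$$\|\rho-\sigma\|_F\ll\kappa,\qquad\tr\sigma\le1,\qquad\tr((2-W)\sigma)\le\av{\Xi_2}\ll\kappa .$$
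By Lemma \ref{lem:SF}, it remains to show that $\var(d(\sigma))\prec\kappa$.

We have $n\sigma_{ii}=1-\tau(G_1)_{ii}-m_i$, where $m_i:=(G_1^{1/2}\Xi_1G_1^{1/2})_{ii}$. The average of the $m_i$ is $\bar m=\av{G_1\Xi_1}$, which is $O(\kappa^{1/4})$ by Cauchy--Schwarz. For $\zeta:=\diag(m_i-\bar m)$, Lemma \ref{lem:had} gives
$$\|\zeta\|_F^2=\tr(G_1^{1/2}\zeta G_1^{1/2}\Xi_1)\prec\|\zeta\|_F\sqrt{n\kappa},$$
so $\av{\zeta^2}\prec\kappa$. Let $\alpha:=1-\tau\av{G_1}-\bar m=1-\tau+o(1)$. Using \eqref{eq:Gii} and $\tau<1$, we conclude that
$$\var(d(\sigma))\le\frac1{\alpha n}\sum_i(n\sigma_{ii}-\alpha)^2\prec\kappa .$$
This proves the proposition.
\end{proof}

\section{Variance bounds and the proof of Theorem \ref{thm:clt}}\label{sec:var}

Let $W=O\diag(\lambda)O^\T$ be drawn from the GOE, and let $\E_O$ and $\Var_O$ refer to the average over $O$ alone. Define
$$h(\lambda):=\tfrac1n\E_OF_\tau(W),\qquad p_a(\lambda):=\E_O\,u_a^\T\rho_Wu_a .$$
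Since $\tr f(W)$ depends only on $\lambda$,
\begin{equation}\label{eq:total}
\Var\big(\tfrac1nF_\tau(W)-\tr f(W)\big)=\E\Var_O\big(\tfrac1nF_\tau(W)\big)+\Var\big(h(\lambda)-\tr f(W)\big).
\end{equation}
We bound the two terms in turn. Below, $\eps>0$ is an arbitrary constant.

\subsection{The eigenvectors}

\begin{lemma}\label{lem:vec}
$\E\Var_O(\frac1nF_\tau(W))\ll n^\eps\omega\kappa^4$.
\end{lemma}

\begin{proof}
Write $\rho=\rho_W$. The function $O\mapsto F_\tau(W)/n$ is Lipschitz. By \eqref{eq:subgrad}, at a point of differentiability its derivative along $e^{tA}O$, for antisymmetric $A$, equals $\tr(A[W,\rho])$. In view of Lemma \ref{lem:haar} and the trivial bound $\|[W,\rho]\|_F\le2\|W\|$, it is enough to prove that
\begin{equation}\label{eq:comm}
\|[W,\rho]\|_F^2\prec\omega\kappa^{3/2}.
\end{equation}

Take $D$ and $S$ from Proposition \ref{prop:cert}. Then $[W,\rho]=[D,\rho]-[S,\rho]$, and Proposition \ref{prop:frob} gives $\|[D,\rho]\|_F^2\prec\kappa^2$. With $\Xi:=nS^{1/2}\rho S^{1/2}$, we have
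$$S\rho-\tfrac\tau n=\tfrac1nS^{1/2}(\Xi-\tau)S^{-1/2},\qquad\|(\Xi+\tau)^{1/2}S^{-1/2}\|^2=\|n\rho+\tau S^{-1}\|.$$
Hence, by \eqref{eq:psi} and Proposition \ref{prop:cert}(a),
$$\|[S,\rho]\|_F^2\le4\|S\rho-\tfrac\tau n\|_F^2\le40\,\Delta(S,\rho)\Big(\|\rho\|+\frac1{n\omega\kappa}\Big).$$
Here $\Delta(S,\rho)\ll\omega\kappa$ by \eqref{eq:gap}, and $\|\rho\|\prec\kappa^{1/2}$ by Proposition \ref{prop:frob}. This proves \eqref{eq:comm}.
\end{proof}

\subsection{The eigenvalues}

The function $h$ is convex and symmetric on $\R^n$. By \eqref{eq:subgrad}, $p$ is a subgradient of $h$. So the gradient of $h(\lambda)-\tr f(W)$ is almost everywhere the vector $w$ with entries
$$w_a:=p_a-f'(\lambda_a).$$

\begin{lemma}[The gradient]\label{lem:grad}
We have $\E\|w\|^2\ll n^\eps\kappa$. If $\lambda$ is typical, then for all $a$ and $k$,
$$|w_a|\ll\frac1a,\qquad\sum_{a\le k}|w_a|\ll\omega^{1/2}+(k/n)^{1/3}.$$
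\end{lemma}

\begin{proof}
For typical $\lambda$, the number $f'(\lambda_a)$ is $O(\kappa)$ and vanishes when $a>r$. The first claim thus follows from $\|p\|^2\le\E_O\|\rho_W\|_F^2$ and Proposition \ref{prop:frob}.

Exchanging $\lambda_a$ and $\lambda_l$ leaves $h$ unchanged, so the subgradient inequality gives $(p_a-p_l)(\lambda_a-\lambda_l)\ge0$. Hence $p$ is a nonincreasing probability vector, and $p_a\le1/a$. This gives the second claim.

For the third, let
$$p_a^0:=b(\kappa-s_a)_++\frac\tau{n\max(s_a,\kappa)},$$
and choose signs $\epsilon_a$ with $\epsilon_a(p_a-p_a^0)=|p_a-p_a^0|$. They depend on $\lambda$ but not on $O$. Put $H:=\omega^{1/2}\kappa\sum_a\epsilon_au_au_a^\T$. The matrix $W+H$ has an admissible spectrum, and we let $\hat\rho$ be the matrix that Proposition \ref{prop:cert} provides for it. By \eqref{eq:mu}, the eigenvalues of the corresponding matrix $bQ+\frac\tau nG$ differ from $p^0$ by $O(\omega^{1/2})$ in $\ell^1$. Thus, with overwhelming probability,
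$$\sum_a|u_a^\T\hat\rho u_a-p_a^0|\ll\omega^{1/2}.$$
By \eqref{eq:gap} we have $\Psi_{W+H}(\hat\rho)\ge\Psi_{W+H}(\rho_W)-O(\omega\kappa)$, while $\Psi_W(\rho_W)\ge\Psi_W(\hat\rho)$. Adding these inequalities gives
$$\tr(H\rho_W)\le\tr(H\hat\rho)+O(\omega\kappa).$$
Divide by $\omega^{1/2}\kappa$ and average over $O$ to obtain $\sum_a|p_a-p_a^0|\ll\omega^{1/2}$. Finally, $\sum_{a\le k}|p_a^0-f'(\lambda_a)|\ll\omega+(k/n)^{1/3}$ by \eqref{eq:sums}.
\end{proof}

The next estimate is a Hardy inequality for $\mathcal H$. The extra convexity of the log-gas near the edge was exploited earlier by Bourgade, Erd\H{o}s and Yau \cite{BEY}.

\begin{lemma}\label{lem:hardy}
Let $\lambda$ be typical, and let $k_*:=\lceil\omega^{1/2}/\kappa\rceil$. If $x\in\R^n$ is supported on $\{1,\dots,k\}$, where $k_*\le k\le n$, then
$$\|x\|_*^2\ll k^{1/3}n^{-4/3}\|x\|^2 .$$
\end{lemma}

\begin{proof}
By duality, it suffices to show that $\sum_{a\le k}v_a^2\ll k^{1/3}n^{-4/3}$ whenever $v^\T\mathcal Hv\le1$. Let $m_k$ be the mean of $v_1,\dots,v_k$. For $k\ge k_*$ we have $\lambda_1-\lambda_k\ll(k/n)^{2/3}$, and so
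\begin{equation}\label{eq:osc}
\sum_{a\le k}(v_a-m_k)^2=\frac1k\sum_{a<l\le k}(v_a-v_l)^2\ll k^{1/3}n^{-4/3}.
\end{equation}
Applying \eqref{eq:osc} with $k':=\min(2k,n)$ in place of $k$ gives $|m_k-m_{k'}|\ll k^{-1/3}n^{-2/3}$. Also $|m_n|\le n^{-1/2}\|v\|\ll1/n$. Summing over dyadic scales, we get $|m_k|\ll k^{-1/3}n^{-2/3}$. With \eqref{eq:osc}, this proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:red}]
Let $\lambda$ be typical. Split $w$ into its restrictions to $[1,k_*]$ and to the intervals $(k,2k]$, where $k=k_*,2k_*,\dots$. By Lemma \ref{lem:hardy}, the first piece has squared $*$-norm $O(\omega^{1/6}\kappa^3\|w\|^2)$. By Lemmas \ref{lem:grad} and \ref{lem:hardy}, the piece on $(k,2k]$ has squared $*$-norm
$$O\big(k^{-2/3}n^{-4/3}(\omega^{1/2}+(k/n)^{1/3})\big).$$
This is $O(\omega^{1/6}\kappa^4)$ for $k=k_*$, and it decreases geometrically along the dyadic scales. Therefore
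$$\|w\|_*^2\ll\omega^{1/6}\kappa^3(\kappa+\|w\|^2).$$
Atypical spectra contribute negligibly to $\E\|w\|_*^2$, since $\|w\|_*^2\le\frac2n\|w\|^2$. By Lemmas \ref{lem:BL} and \ref{lem:grad}, the last term of \eqref{eq:total} is $O(n^\eps\omega^{1/6}\kappa^4)$. Lemma \ref{lem:vec} handles the other term. Since $n^2\kappa^4\asymp n^{2/5}$ and $\omega^{1/6}\asymp n^{-1/360}$, the theorem follows.
\end{proof}

\subsection{The limit law}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
For a function $g$, let $L_g$ denote $\sum_ag((\lambda_a-2)/\kappa)$ minus its expectation. Suppose that $g\in C^1$, that $g'$ grows at most polynomially and vanishes on $(-\infty,-2]$, and that $|g'|\le\delta$ on $[-2,1]$. For typical $\lambda$, the gradient of $L_g$ is supported on $\{1,\dots,r\}$ and has entries at most $\delta/\kappa$. Lemma \ref{lem:hardy} gives
$$\|\nabla L_g\|_*^2\ll r^{4/3}n^{-4/3}\kappa^{-2}\delta^2\ll\delta^2 .$$
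Applying Lemma \ref{lem:BL} to $L_g$ and then to $L_g^2$, we obtain
\begin{equation}\label{eq:mom}
\E L_g^2\ll\delta^2+o(1),\qquad\E L_g^4\ll\delta^4+o(1).
\end{equation}

Now take $g(x):=\frac12(1+x)_+^2$. Approximate $g$ in $C^1([-2,1])$ by smooth functions $g_j$ supported in $[-2,2]$, so that $V(g_j)\to V(g)$. By Lemma \ref{lem:edge}, $L_{g_j}\to N(0,V(g_j))$; centering at the mean is justified by the bounded variance. Applying \eqref{eq:mom} to $g-g_j$ and to $g$, we find that $L_g\to N(0,V(g))$ in distribution and $\E L_g^2\to V(g)$.

For $t>0$, the Fourier transform of $g(-x^2)=\frac12(1-x^2)_+^2$ is $\sqrt\pi\,(2/t)^{5/2}J_{5/2}(t)$. By Plancherel's theorem and the Weber--Schafheitlin integral,
$$V(g)=\frac{64\pi}{4\pi^2}\int_0^\infty t^{-4}J_{5/2}(t)^2\,dt=\frac{16}\pi\cdot\frac1{36\pi}=\frac4{9\pi^2}.$$
The centered version of $n\tr f(W)$ is $nb\kappa^2L_g$, and $\frac2{3\pi}nb\kappa^2=c_\tau n^{1/5}$. Both assertions now follow from Theorem \ref{thm:red}.
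\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:chaos}]
We use Chatterjee's argument that superconcentration implies chaos \cite{C2}. The optimizer is almost surely the gradient of $F_\tau$. The Hermite expansion shows that $t\mapsto\E\tr(X_0X_t)$ is nonnegative and nonincreasing, and that
$$\Var F_\tau(W)=\frac2n\int_0^\infty e^{-t}\,\E\tr(X_0X_t)\,dt .$$
Hence $\E\tr(X_0X_t)\ll n^{7/5}/t$ for $t\le1$. For typical $\lambda$, Lemma \ref{lem:grad} gives $\sum_{a\le r}p_a=1-\tau+o(1)$. Thus $\E\tr X_0^2\ge n^2\E\|p\|^2\gg n^2/r\asymp n^{8/5}$.
\end{proof}

\section{The Two Moment Theorem}\label{sec:two}

We now fix $\tau>0$ and prove Theorem \ref{thm:two}. For $i\ne j$, let $\partial_{ij}$ denote the derivative in the direction $E_{ij}:=e_ie_j^\T+e_je_i^\T$. The derivative bounds needed for the replacement argument hold deterministically. They reflect the self-concordance of $\log\det$ \cite{NN} and the constraint on the diagonal.

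\begin{lemma}[Derivative bounds]\label{lem:der}
For every real symmetric $W$, all $i\ne j$ and $k\ne l$, and all integers $\alpha,\beta\ge0$ with $1\le\alpha+\beta\le6$,
$$|\partial_{ij}^\alpha\partial_{kl}^\beta F_\tau(W)|\le C\tau^{1-\alpha-\beta},$$
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $X$ be the optimizer for $W$. It is positive definite, and $W+\tau X^{-1}$ is diagonal. Let $\mathcal L$ be the space of symmetric $Y$ for which $X^{1/2}YX^{1/2}$ has zero diagonal. The elements of $\mathcal E_n$ are the matrices $X^{1/2}(1+Y)X^{1/2}$ with $Y\in\mathcal L$ and $Y\ge-1$. Writing $\tilde H:=X^{1/2}HX^{1/2}$, we get
\begin{equation}\label{eq:local}
F_\tau(W+H)-F_\tau(W)=\tr(HX)+\max_Y\big\{\tr(\tilde HY)+\tau\tr(\log(1+Y)-Y)\big\}.
\end{equation}
Let $\mathcal P$ be the orthogonal projection onto $\mathcal L$. The objective in \eqref{eq:local} is concave, and its critical points are the solutions of
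\begin{equation}\label{eq:fixed}
Y=\mathcal P\big(\tau^{-1}\tilde H+Y^2(1+Y)^{-1}\big).
\end{equation}

Extend $\mathcal P$ complex linearly, and take $H=z_1E_{ij}+z_2E_{kl}$ with complex $|z_1|,|z_2|<\tau/40$. The columns of $X^{1/2}$ are unit vectors, so $\|\tilde H\|_F$ and $|\tr(HX)|$ are at most $\tau/10$. On the complex ball $\|Y\|_F\le1/5$, the map $Y\mapsto Y^2(1+Y)^{-1}$ is bounded by $1/20$ and has Lipschitz constant at most $9/16$. Thus the right side of \eqref{eq:fixed} is a contraction of this ball, and its fixed point is holomorphic in $(z_1,z_2)$. Substituting it in \eqref{eq:local} extends the left side to a holomorphic function of size $O(\tau)$ on the bidisc. Cauchy's estimates finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Let $\Phi(W):=\varphi(F_\tau(W)-\tr W)$ and $M:=\max_{1\le k\le6}\|\varphi^{(k)}\|_\infty$. The function $\Phi$ depends only on the off-diagonal entries. By Lemma \ref{lem:der}, its derivatives of orders $1$ through $6$ in any two entries are $O(M)$.

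Replace the entries of $W_n$ by those of an independent copy of $W_n'$, one at a time. Consider the step for the entry $(i,j)$, and let $W^0$ be the current matrix with this entry set to zero. The first two moments agree, so by Taylor's theorem the step changes $\E\Phi$ by
\begin{equation}\label{eq:swap}
O\big(n^{-3/2}|\E\Theta(W^0)|\big)+O(Mn^{-2}),\qquad\Theta:=\partial_{ij}^3\Phi .
\end{equation}

Let $\Sigma$ be the diagonal matrix that changes the sign of the $i$th coordinate. Conjugation by $\Sigma$ preserves $\mathcal E_n$ and the determinant, and hence leaves $\Phi$ invariant. It sends $E_{ij}$ to $-E_{ij}$, so
$$\Theta(\Sigma W^0\Sigma)=-\Theta(W^0).$$
On the other hand, both $W^0$ and $\Sigma W^0\Sigma$ have independent entries. Their laws differ in at most $n-2$ positions above the diagonal, and in those positions the first two moments agree. A second replacement argument, applied to $\Theta$ with a third order remainder, gives
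$$2|\E\Theta(W^0)|=|\E\Theta(W^0)-\E\Theta(\Sigma W^0\Sigma)|\ll n\cdot Mn^{-3/2}.$$
Thus \eqref{eq:swap} is $O(Mn^{-2})$. Summing over the $\binom n2$ steps proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} R. J. Adler, J. E. Taylor, \emph{Random Fields and Geometry}, Springer, 2007.

\bibitem{AGZ} G. W. Anderson, A. Guionnet, O. Zeitouni, \emph{An Introduction to Random Matrices}, Cambridge University Press, 2010.

\bibitem{AB} T. Aspelmeier, A. Braun, \emph{Sample-to-sample fluctuations and bond chaos in the $m$-component spin glass}, Phys. Rev. B 81 (2010), 094439.

\bibitem{AM} T. Aspelmeier, M. A. Moore, \emph{Generalized Bose--Einstein phase transition in large-$m$ component spin glasses}, Phys. Rev. Lett. 92 (2004), 077201.

\bibitem{BaL} J. Baik, J. O. Lee, \emph{Fluctuations of the free energy of the spherical Sherrington--Kirkpatrick model}, J. Stat. Phys. 165 (2016), 185--224.

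\bibitem{BN} A. Bhardwaj, V. Narayanan, \emph{Optimal solution ranks in the Max-Cut semidefinite relaxation}, arXiv:2610.34324.

\bibitem{BEY} P. Bourgade, L. Erd\H{o}s, H.-T. Yau, \emph{Edge universality of beta ensembles}, Comm. Math. Phys. 332 (2014), 261--353.

\bibitem{BL} H. J. Brascamp, E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.

\bibitem{C1} S. Chatterjee, \emph{A generalization of the Lindeberg principle}, Ann. Probab. 34 (2006), 2061--2076.

\bibitem{C2} S. Chatterjee, \emph{Superconcentration and Related Topics}, Springer, 2014.

\bibitem{DS} K. R. Davidson, S. J. Szarek, \emph{Local operator theory, random matrices and Banach spaces}, Handbook of the Geometry of Banach Spaces, Vol. I, North-Holland, 2001, 317--366.

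\bibitem{EYY} L. Erd\H{o}s, H.-T. Yau, J. Yin, \emph{Rigidity of eigenvalues of generalized Wigner matrices}, Adv. Math. 229 (2012), 1435--1515.

\bibitem{GW} M. X. Goemans, D. P. Williamson, \emph{Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming}, J. ACM 42 (1995), 1115--1145.

\bibitem{H} M. B. Hastings, \emph{Ground state and spin glass phase of the large $N$ infinite range spin glass via supersymmetry}, J. Stat. Phys. 99 (2000); arXiv:cond-mat/9906186.

\bibitem{LDY} L. W. Lee, A. Dhar, A. P. Young, \emph{Spin glasses in the limit of an infinite number of spin components}, Phys. Rev. E 71 (2005), 036146.

\bibitem{LSX} Y. Li, K. Schnelli, Y. Xu, \emph{Central limit theorem for mesoscopic eigenvalue statistics of deformed Wigner matrices and sample covariance matrices}, Ann. Inst. Henri Poincar\'e Probab. Stat. 57 (2021), 506--546.

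\bibitem{LX} Y. Li, Y. Xu, \emph{On fluctuations of global and mesoscopic linear statistics of generalized Wigner matrices}, Bernoulli 27 (2021), 1057--1076.

\bibitem{MS} A. Montanari, S. Sen, \emph{Semidefinite programs on sparse random graphs and their application to community detection}, Proc. STOC 2016; arXiv:1504.05910.

\bibitem{NN} Y. Nesterov, A. Nemirovskii, \emph{Interior-Point Polynomial Algorithms in Convex Programming}, SIAM, 1994.

\bibitem{ORS} \emph{Optimal rank and stability of random semidefinite programs}, preprint, arXiv:2612.48601.

\bibitem{TV} T. Tao, V. Vu, \emph{Random matrices: universality of local eigenvalue statistics}, Acta Math. 206 (2011), 127--204.

\bibitem{TW} C. A. Tracy, H. Widom, \emph{On orthogonal and symplectic matrix ensembles}, Comm. Math. Phys. 177 (1996), 727--754.

\bibitem{T} J. A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. 12 (2012), 389--434.

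\end{thebibliography}

\end{document}
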